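\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sym}{\operatorname{sym}}
\begin{document}

\title{Completeness of constant coefficient Sobolev metrics on the space of immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mumford has conjectured that Sobolev metrics of sufficiently high order on spaces of immersions are geodesically complete. We consider the metrics with constant coefficients on the immersions of a closed $m$-manifold into a Riemannian manifold of bounded geometry. We show that the conjecture is true if $m\leq5$ and false if $m\geq7$. For $m\leq5$, every such metric of order at least six is complete, and any two smooth shapes in the same component are joined by a smooth minimal geodesic. For $m\geq7$, there is an arbitrarily small perturbation of Euclidean space in which, for every order, some geodesic of smooth $m$-tori breaks down in finite time.
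\end{abstract}

\section{Introduction}

This paper is concerned with the existence of geodesics for the Riemannian metrics used to compare shapes. Michor and Mumford [12] found that the $L^{2}$ metric gives distance zero between any two planar curves in the same component. Shah [16] studied conformal factors which restore a positive distance, and showed that for the simplest of them only very special paths are minimal. He singled out the existence of minimal geodesics as a key question and the space of closed surfaces as the real objective. Attention has since moved to the Sobolev metrics
\[
G_{f}(h,h)=\sum_{j=0}^{k}a_{j}\int_{M}|\nabla^{j}h|^{2}\,vol
\]
and their variants [1]. Around 2013, Mumford conjectured that Sobolev metrics are geodesically complete when $k$ is large (see [3] for the history). This was proved for planar curves by Bruveris, Michor and Mumford [7]. Metric completeness and minimal geodesics of class $H^{k}$ followed in [5,13], and curves in a manifold were treated in [2]. For surfaces in Euclidean space, Bauer, Maor and Wirth [3] proved completeness after inserting weights which depend on the mean curvature. They formulate the weighted problem for an ambient manifold of bounded geometry, and they leave open whether the weights are needed.

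We decide the question for the metrics without weights in every dimension $m$ but one. In \S3, we prove completeness in every ambient manifold of bounded geometry when $m\leq5$ and $k>m/2+3$. The difficulty is that $G$ controls $\nabla h$ only through the Sobolev constant of the induced metric, which itself changes along the path. We measure the smallest scale $r$ of that metric by means of the Ricci flow, whose use for smoothing goes back to [4]. Up to a diffeomorphism, the variation of the metric is governed by the Hessian of $h$, which is nearly parallel at scale $r$. A nearly parallel Hessian turns out to be nearly zero on the plane of largest curvature. This gains a factor $r^{2}$, against a Sobolev constant $r^{-(m-1)/2}$.

In \S4, we show that a geodesic with smooth end points is smooth, also when the parametrization of one end point is left free. This gives minimal geodesics in the space of smooth shapes. It also answers a question asked for curves by Bruveris [5], who later proved smoothness when the end points are fixed and not conjugate [6].

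In \S5, we disprove the conjecture for every $m\geq7$ and every order. The holonomy of a short loop, which is an error term in the completeness proof of [2], is used there to shrink a small torus to a point at finite cost. The case $m=6$ is not settled here. Neither is the case of an exactly Euclidean ambient space with $m\geq6$, and we do not claim that the bound on $k$ in \S3 is optimal.

\section{The Framework}

Let $M$ be a closed connected manifold of dimension $m$. Let $(N,\bar{g})$ be a complete Riemannian manifold of \emph{bounded geometry}: the injectivity radius is positive, and the curvature tensor and each of its covariant derivatives are bounded. The space of smooth shapes is
\[
B_{i}(M,N)=Imm(M,N)/Diff(M).
\]
An immersion $f$ induces a metric $g=f^{\ast}\bar{g}$ and a connection $\nabla$ on tensors with values in $f^{\ast}TN$. Fix an integer $k>m/2+1$ and constants $a_{j}\geq0$ with $a_{0},a_{k}>0$. For a vector field $h$ along $f$, put
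\begin{equation}\label{G}
\|h\|_{G}^{2}=G_{f}(h,h)=\sum_{j=0}^{k}a_{j}\int_{M}|\nabla^{j}h|^{2}\,vol_{g}.
\end{equation}
The distance between two shapes is the infimum of the lengths of paths joining their lifts. Integration by parts gives $\|\nabla T\|_{2}^{2}\leq\sqrt{m}\,\|T\|_{2}\|\nabla^{2}T\|_{2}$ for every tensor $T$. Hence, with constants independent of $f$,
\begin{equation}\label{interp}
\|\nabla^{j}h\|_{2}\leq C\|\nabla^{i}h\|_{2}^{\frac{l-j}{l-i}}\|\nabla^{l}h\|_{2}^{\frac{j-i}{l-i}}\quad(i<j<l),\qquad\|\nabla^{j}h\|_{2}\leq C\|h\|_{G}\quad(j\leq k).
\end{equation}

Let $Imm^{s}$ denote the immersions of Sobolev class $H^{s}$. As in [9], it is convenient to place $N$ in an open subset of a vector space. Embed $N$ as a closed submanifold of $\R^{n}$ and let $\pi:\tilde{N}\rightarrow N$ be a tubular neighborhood invariant under $\iota=2\pi-id$. Give $\tilde{N}$ the metric $\pi^{\ast}\bar{g}+|d(id-\pi)|^{2}$. Then $\iota$ is an isometry with fixed set $N$, so $N$ is totally geodesic. Thus $G$ is the restriction of the metric (\ref{G}) on the open set $Imm^{k}(M,\tilde{N})\subset H^{k}(M,\R^{n})$.

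Let $\partial$ be a fixed smooth connection on $M$, and let $U=(f,\partial f)$, $Z=(h,\partial h)$. The Christoffel symbols of $\nabla$ have the form $a(U)\partial U+a(U)$, where $a$ stands for smooth functions of the injective $1$-jet $U$. By induction, $\nabla^{k}h-\partial^{k}h$ is a sum of terms
\[
a(U)\,\partial^{\alpha_{1}}U\cdots\partial^{\alpha_{l}}U\,\partial^{\beta}Z,\qquad\textstyle\sum\alpha_{i}+\beta\leq k-1,\quad\beta\leq k-2.
\]
Suppose that $U$ takes its values in a fixed compact set of injective jets. By the inequalities of H\"older and Gagliardo--Nirenberg, the $L^{2}$ norm of such a term is at most $C\left[(1+\|f\|_{H^{k}})\|h\|_{C^{1}}\right]^{1-\theta}\|h\|_{H^{k}}^{\theta}$, where $\theta=\beta/(k-1)<1$. Young's inequality gives
\begin{equation}\label{tame}
\|h\|_{H^{k}}\leq C\|\nabla^{k}h\|_{2}+C(1+\|f\|_{H^{k}})\|h\|_{C^{1}},
\end{equation}
where $C$ depends only on the compact set.

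Next, write
\begin{equation}\label{BD}
G_{f}(h,h)=B_{f}(\mathcal{D}_{f}h,\mathcal{D}_{f}h),\qquad\mathcal{D}_{f}h=(\sqrt{a_{j}}\,\nabla^{j}h)_{j\leq k}.
\end{equation}
Here $B_{f}$ is an inner product on $L^{2}$ which depends smoothly on $f\in C^{1}$. Multiplication $H^{a}\times H^{b}\rightarrow H^{c}$ is bounded if $c\leq\min(a,b)$, $a+b>0$ and $c<a+b-m/2$ [15]. Fix $k'<k$ close to $k$; in particular $k'>m/2+1$. Applying $\nabla$ one step at a time, we see that $\mathcal{D}$ is a smooth map from $Imm^{s}$ to the bounded operators $H^{s}\rightarrow H^{s-k}$, both for $s=k$ and for $s=k'$. So $G$ is smooth on $Imm^{k}$. It is a strong metric by (\ref{tame}), since $\|h\|_{C^{1}}\leq\epsilon\|h\|_{H^{k}}+C_{\epsilon}\|h\|_{2}$.

We use two general facts. A metrically complete strong Riemannian manifold is geodesically complete [11, VIII, Prop.~6.5]. A smooth map between open sets of $H^{k}$ maps which commutes with reparametrizations restricts to a smooth map on $H^{l}$ maps for each integer $l\geq k$ [6]. Applied to the exponential map, the second fact shows that a geodesic with smooth position and velocity at one time is smooth as long as it exists in $Imm^{k}$.

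\section{Completeness when $m\leq5$}

\begin{theorem}\label{main}
Let $2\leq m\leq5$ and $k>m/2+3$. Then $(Imm^{k}(M,N),G)$ is metrically complete. Every geodesic exists for all time, and it is smooth if its initial data are smooth.
\end{theorem}

The proof rests on five lemmas, which hold in every dimension $m\geq2$. In this section, $a\lesssim b$ means $a\leq Cb$ with $C$ depending only on $m$, $k$, the $a_{j}$, $N$ and the number of derivatives involved. For standard facts about the Ricci flow, see [8].

\medskip
\textbf{Regular Metrics}

Let $g$ be a smooth metric on $M$ and let $g_{s}$ be its Ricci flow, $\partial_{s}g_{s}=-2Ric$. Define
\[
\Phi(g)=\sup_{0<s\leq1}\sqrt{s}\,\max|sec(g_{s})|,
\]
with $\Phi(g)=\infty$ if the flow does not exist on $[0,1]$. The flow depends continuously on $g$, and it continues as long as the curvature stays bounded. Therefore, in the $C^{\infty}$ topology, $\Phi$ is continuous on the open set $\{\Phi<\infty\}$ and the set $\{\Phi\leq1\}$ is closed. By scaling,
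\begin{equation}\label{scale}
\Phi(e^{t}g)\leq e^{-t/2}\Phi(g)\qquad(t\geq0).
\end{equation}

Suppose that $\Phi(g)\leq1$. Since $\int_{0}^{1}s^{-1/2}ds=2$, lengths measured by $g$ and by $g_{s}$ differ at most by the factor $\lambda=e^{2(m-1)}$. Put $\ell_{o}=1/\lambda$. A loop at $x$ of $g$-length at most $2\ell_{o}$ has $g_{1}$-length at most $2<\pi$. As $|sec(g_{1})|\leq1$, it lifts under the exponential map of $g_{1}$ to a path in $T_{x}M$ starting at $0$. Call the loop \emph{essential} if the lift is not closed. The end point of the lift lies in $\exp_{x}^{-1}(x)$, in which $0$ is isolated, and it depends continuously on the loop and on $g$. Being essential is thus both an open and a closed condition, for uniform convergence of such loops. Let $\ell(g)$ be the least $g$-length of an essential loop, or $2\ell_{o}$ if there is none. By the Arzel\`a--Ascoli theorem, the least length is attained and $\ell$ is continuous on $\{\Phi\leq1\}$. If $\ell(g)<2\ell_{o}$, a shortest essential loop is a closed geodesic of $g$.

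We say that $g$ is \emph{regular} if $\Phi(g)\leq1$ and $\ell(g)\geq\ell_{o}$. Short geodesic loops of $g_{1}$ are essential. So by Klingenberg's lemma, the injectivity radius of $g_{1}$ is at least $\ell_{o}/2\lambda$ when $g$ is regular.

We also need coordinates on $N$. Given $p\in N$, multiply the normal coordinates at $p$ by a fixed cut-off function. This gives functions $y^{a}$ on $N$, with gradients $E_{a}$, such that for $\bar{d}=dist(p,\cdot)$,
\begin{equation}\label{coord}
|y^{a}|\leq\bar{d},\quad|E_{a}|\lesssim1,\quad|\nabla E_{a}|\lesssim\min(\bar{d},1),\quad\Big|\sum_{a}dy^{a}\otimes E_{a}-Id\Big|\lesssim\bar{d}^{\,2}.
\end{equation}

\begin{lemma}\label{sob}
Let $k>m/2+3$, $g=f^{\ast}\bar{g}$ and $r\leq1$, and suppose that $r^{-2}g$ is regular. Then
\[
\|h\|_{\infty}\lesssim r^{-m/2}\|h\|_{G},\qquad\|\nabla^{j}h\|_{\infty}\lesssim r^{-(m-1)/2}\|h\|_{G}\quad(j=1,2,3).
\]
\end{lemma}

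\textbf{Proof: }Let $\Lambda=r^{-(m-1)/2}\|h\|_{G}$, $u_{j}=|\nabla^{j}h|$ and $b_{j}=\max u_{j}$. Then $|du_{j}|\leq u_{j+1}$. Measure balls, distances and the diameter $D$ in the metric $r^{2}(r^{-2}g)_{1}$, which is uniformly equivalent to $g$. For a fixed $\epsilon>0$, its balls of radius $\epsilon r$ are uniformly bi-Lipschitz to Euclidean balls. In particular, $D\gtrsim r$.

Apply the first order Sobolev inequality $k-4$ times on such a ball. Since $k-4>m/2-1$, there is $p>m$ such that the $L^{p}$ averages of $u_{0},\dots,u_{4}$ are $\lesssim r^{-m/2}\|h\|_{G}$. By Morrey's inequality, the oscillation of $u_{0},\dots,u_{3}$ on the ball is $\lesssim r^{1/2}\Lambda$. This proves the first assertion.

Cover a minimal geodesic of length $\delta$ from $x$ to $y$ by a chain of $O(1+\delta/r)$ such balls with bounded overlap. By Poincar\'e's inequality, the averages of $u_{j}$ over consecutive balls $B,B'$ differ by $\lesssim r^{1-m/2}\|u_{j+1}\|_{L^{2}(B\cup B')}$. Summing with the Schwarz inequality, we get
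\begin{equation}\label{osc}
|u_{j}(x)-u_{j}(y)|\lesssim(\delta+r)^{1/2}\Lambda\qquad(j\leq3).
\end{equation}
The same chains show that every unit ball has volume $\gtrsim\min(D,1)r^{m-1}$. If $D$ exceeds a fixed constant, every unit ball contains a point where $u_{j}\lesssim\Lambda$, and (\ref{osc}) finishes the proof.

Suppose that $D$ is small, and put $n_{j}=Vol(M)^{-1/2}\|\nabla^{j}h\|_{2}$. Then
\[
n_{j}\lesssim D^{-1/2}\Lambda\quad(j\leq k),\qquad b_{j}\leq n_{j}+CD^{1/2}\Lambda\quad(j\leq3).
\]
Use (\ref{coord}) at a point of $f(M)$, and let $\alpha_{a}=\langle\nabla h,E_{a}\circ f\rangle$. At a critical point of the function $\langle h,E_{a}\circ f\rangle$, we have $|\alpha_{a}|\lesssim Db_{0}$. Everywhere, $|\nabla\alpha_{a}|\lesssim b_{2}+Db_{1}$. Hence $b_{1}\lesssim D(b_{0}+b_{2})+D^{2}b_{1}$, and so $n_{1}\leq b_{1}\lesssim D^{1/2}\Lambda$. Since $k\geq5$, (\ref{interp}) gives
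\[
n_{j}\lesssim n_{1}^{(5-j)/4}n_{5}^{(j-1)/4}\lesssim D^{(3-j)/4}\Lambda\leq\Lambda\qquad(j=1,2,3).
\]
Q.E.D.

\medskip
\textbf{Variation of the Induced Metric}

Call a symmetric $2$-tensor $q$ \emph{$\eta$-admissible} for $g$ if, for each $x_{o}\in M$, it can be written as
\begin{equation}\label{adm}
q=L_{X}g+\sum_{a=1}^{\dim N}\varphi_{a}S_{a}+e.
\end{equation}
Here $X$ is a smooth vector field, the $\varphi_{a}$ are smooth functions, and $S_{a},e$ are smooth symmetric tensors. They are required to satisfy, with $d=dist_{g}(x_{o},\cdot)$ and some smooth vector fields $Y_{a}$,
\[
|\varphi_{a}|\leq d,\qquad|\nabla S_{a}|\leq\eta,\qquad|S_{a}-L_{Y_{a}}g|\leq\eta d,\qquad|e|\leq\eta d^{2}.
\]
No bound on $S_{a}$ itself is assumed.

\begin{lemma}\label{dec}
Let $q$ be the variation of $g=f^{\ast}\bar{g}$ in the direction $h$. For every $r>0$, the tensor $r^{-2}q$ is $\eta$-admissible for $r^{-2}g$, with $\eta\lesssim r^{2}\sum_{j=1}^{3}\|\nabla^{j}h\|_{\infty}$.
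\end{lemma}

\textbf{Proof: }Use (\ref{coord}) at $f(x_{o})$, and note that $\bar{d}\circ f\leq d$. Put
\[
\varphi_{a}=y^{a}\circ f,\quad\alpha_{a}=\langle\nabla h,E_{a}\circ f\rangle,\quad S_{a}=-2\sym\langle\nabla^{2}h,E_{a}\circ f\rangle,
\]
and let $Y_{a}=-\alpha_{a}^{\sharp}$, $X=\sum\varphi_{a}\alpha_{a}^{\sharp}$. Then $|\nabla S_{a}|\lesssim|\nabla^{2}h|+|\nabla^{3}h|$ and $|S_{a}-L_{Y_{a}}g|\lesssim d|\nabla h|$. Up to errors $O(d^{2}|\nabla h|)$,
\[
q=2\sym\langle df,\nabla h\rangle=2\sum\sym(d\varphi_{a}\otimes\alpha_{a})=L_{X}g+\sum\varphi_{a}L_{Y_{a}}g=L_{X}g+\sum\varphi_{a}S_{a}.
\]
This is the case $r=1$. In general, replace $\varphi_{a},S_{a},Y_{a},e$ by $\varphi_{a}/r,\ S_{a}/r,\ rY_{a},\ e/r^{2}$. Q.E.D.

\medskip
\textbf{Estimates along the Ricci Flow}

Let $\nabla_{s}$ be the time derivative on tensors for which $g_{s}$ is parallel; on vector fields, $\nabla_{s}Y=\partial_{s}Y-Ric(Y)$. Put $\Box=\nabla_{s}-\Delta$, where $\Delta=tr\nabla^{2}$. Let $R$ be the curvature tensor, with the sign for which $R_{1212}$ is the sectional curvature. A star denotes a universal bilinear contraction. If $\Phi(g)\leq1$, Shi's estimates on $[s/2,s]$ give
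\begin{equation}\label{shi}
|\nabla^{j}R|\lesssim s^{-(j+1)/2}.
\end{equation}

\begin{lemma}\label{heat}
Let $\Phi(g)\leq1$ and $0<\sigma\leq1$. Let $W=1$ or $W=1+\sigma^{-2}dist_{g}(x_{o},\cdot)^{2}$. Suppose that a smooth tensor $u$ satisfies $\Box u=R\ast u+v$ on $[0,\sigma^{2}]$, with $|u(0)|\leq aW$ and $|\nabla^{j}v|\lesssim b\,s^{-(j+1)/2}W$ for all $j$. Then
\[
|\nabla^{j}u|\lesssim(a+b\sqrt{s})\,s^{-j/2}\,W.
\]
\end{lemma}

\textbf{Proof: }Replace $W$ by the comparable function $W_{s}$ defined with the distance of $g_{s}$. The bound $|Ric|\lesssim s^{-1/2}$ and the Laplacian comparison theorem give
\[
(\partial_{s}-\Delta)W_{s}\geq-C(\sigma^{-2}+s^{-1/2})W_{s}
\]
in the barrier sense. Where $u\neq0$, we have $(\partial_{s}-\Delta)|u|\leq Cs^{-1/2}|u|+|v|$. The integral of $\sigma^{-2}+s^{-1/2}$ over $[0,\sigma^{2}]$ is at most $3$, so the maximum principle proves the case $j=0$. Now rescale the time interval $[s/2,s]$ to $[1/2,1]$ and pull back by the exponential map at any point. By (\ref{shi}), the equation becomes a uniformly parabolic system with uniformly smooth coefficients on a ball of fixed radius. On that ball $W$ varies by a bounded factor, since $\sqrt{s}\leq\sigma$. Interior estimates give the remaining cases. Q.E.D.

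\medskip
For a symmetric endomorphism $S$, let $[R,S]$ be the tensor $(X,Y)\mapsto[R(X,Y),S]$.

\begin{lemma}\label{alg}
Let $R$ be an algebraic curvature tensor and let $S$ be symmetric.

(i) The four tensors obtained by applying $S$ to one argument of $R$ differ from each other by universal linear expressions in $[R,S]$.

(ii) Suppose that $K=\max|sec|>0$ is attained on the plane $\Pi$ and that $|[R,S]|\leq\eta K$. Then there is a number $c$ such that $|Sv-cv|\lesssim\eta|v|$ for all $v\in\Pi$.
\end{lemma}

\textbf{Proof: }(i) Work modulo linear expressions in $[R,S]$. By definition, $S$ may be moved between the last two arguments, and hence also between the first two. The tensor $R(X,Y,Z,SV)$ is therefore skew in $Z,V$. It is skew in $X,Y$ and satisfies the Bianchi identity in $X,Y,Z$. These properties imply symmetry in pairs by the usual linear computation, and this moves $S$ from the fourth argument to the second.

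(ii) Replacing $R$ by $\pm R/K$, assume that $sec(\Pi)=K=1$. For any orthonormal basis $e_{1},e_{2}$ of $\Pi$, maximality gives
\begin{equation}\label{crit}
R(v,e_{2},e_{1},e_{2})=sec(\Pi)\langle v,e_{1}\rangle\quad\text{for all }v.
\end{equation}
Write $S=\lambda_{0}+\sum\gamma_{i}P_{i}$. Here $\lambda_{0}$ is the least eigenvalue, the $\gamma_{i}>0$ are the gaps between consecutive distinct eigenvalues, and $P_{i}$ projects onto the eigenspaces above the $i$th gap. Fix $i$, and let $Q$ be whichever of $P_{i}$, $1-P_{i}$ satisfies $|Qe_{2}|^{2}\leq1/2$. In an eigenbasis of $S$, one sees that $|[R,Q]|\leq\eta/\gamma_{i}$. Write $Qe_{1}=Q^{3}(Qe_{1})$ and use (i) to move three factors $Q$:
\begin{align*}
|Qe_{1}|^{2}=R(Qe_{1},e_{2},e_{1},e_{2})&\leq R(Qe_{1},Qe_{2},Qe_{1},Qe_{2})+C|Qe_{1}|\eta/\gamma_{i}\\
&\leq|Qe_{1}|^{2}|Qe_{2}|^{2}+C|Qe_{1}|\eta/\gamma_{i}.
\end{align*}
Hence $|Qe_{1}|\lesssim\eta/\gamma_{i}$. If $|Qe_{1}|^{2}\leq1/2$, interchanging $e_{1}$ and $e_{2}$ gives $|Qe_{2}|\lesssim\eta/\gamma_{i}$. Otherwise $|Qe_{2}|\leq|Qe_{1}|$, and the same bound holds. So there is $\epsilon_{i}\in\{0,1\}$ with $\gamma_{i}|P_{i}v-\epsilon_{i}v|\lesssim\eta|v|$ on $\Pi$. Take $c=\lambda_{0}+\sum\gamma_{i}\epsilon_{i}$. Q.E.D.

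\medskip
The next lemma is the central step. It says that a dilation at rate $O(\eta)$ makes up for any $\eta$-admissible variation.

\begin{lemma}\label{key}
There is a constant $A$ with the following property. Let $g(t)$, $-\epsilon<t\leq0$, be a $C^{1}$ family of regular metrics, and let $g=g(0)$. Suppose that $g'(0)=\mu g+q$, where $q$ is $\eta$-admissible for $g$ and $\mu>A\eta$. Then $\ell(g)>\ell_{o}$ and $\Phi(g)<1$.
\end{lemma}

\textbf{Proof: }We rule out equality in each of the two conditions.

\paragraph{The case $\ell(g)=\ell_{o}$:}
Let $\gamma$ be a shortest essential loop, with unit tangent $T$, and use (\ref{adm}) with $x_{o}$ on $\gamma$. Then $d\leq1$ on $\gamma$. Since $\gamma$ is a closed geodesic, $(L_{X}g)(T,T)$ has average zero for every vector field $X$. Thus the average of $S_{a}(T,T)$ is $O(\eta)$. Its derivative along $\gamma$ is also $O(\eta)$, so $|S_{a}(T,T)|\lesssim\eta$. Consequently the average of $q(T,T)$ is $O(\eta)$, and the logarithmic derivative of the length of $\gamma$ at $t=0$ is $\mu/2+O(\eta)$. This is positive if $A$ is large. Then $\gamma$ is essential and shorter than $\ell_{o}$ for small $t<0$, a contradiction.

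\paragraph{The case $\Phi(g)=1$:}
The supremum defining $\Phi$ is attained at a time $s=\sigma^{2}>0$, on a plane $\Pi$ at a point $x_{o}$. Thus $|sec(\Pi)|=1/\sigma$. Let $d=dist_{g}(x_{o},\cdot)$ and $W=1+d^{2}/\sigma^{2}$, so that $d\leq\sigma W$.

For a symmetric tensor $p$, let $p_{s}$ solve the Lichnerowicz heat equation
\[
\Box p_{s}=2\mathring{R}p_{s},\qquad p_{0}=p,\qquad(\mathring{R}p)_{ij}=R_{iajb}\,p_{ab}.
\]
This is the linearization of the Ricci--DeTurck flow with background $g_{s}$. That flow depends smoothly on its initial metric, and at each time it is isometric to the Ricci flow of the same initial metric.

Let $\vartheta(u)$ be the derivative of $\log|sec(\Pi)|$ at the metric $g_{\sigma^{2}}$ in the direction $u$. The variation formula for the curvature and (\ref{crit}) give, in an orthonormal basis of $\Pi$,
\begin{equation}\label{theta}
\vartheta(u)=\pm\sigma\left(\nabla_{1}\nabla_{2}u_{12}-\tfrac12\nabla_{1}\nabla_{1}u_{22}-\tfrac12\nabla_{2}\nabla_{2}u_{11}\right)-u_{22}.
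\end{equation}
Put $\Theta(p)=\vartheta(p_{\sigma^{2}})$. For every $C^{1}$ family $\tilde{g}(t)$ with $\tilde{g}(0)=g$, the definition of $\Phi$ gives
\[
\log\Phi(\tilde{g}(t))\geq t\,\Theta(\tilde{g}'(0))+o(t).
\]
Apply this to the pull-backs of $g$ by a flow, to $e^{t}g$ using (\ref{scale}), and to $g(t)$. We get
\begin{equation}\label{three}
\Theta(L_{X}g)=0,\qquad\Theta(g)\leq-\tfrac12,\qquad\Theta(g'(0))\geq0.
\end{equation}
It therefore suffices to prove that $|\Theta(q)|\lesssim\eta$. Use (\ref{adm}) at $x_{o}$. Lemma \ref{heat} and (\ref{theta}) give $|\Theta(p)|\lesssim\sigma^{-1}\sup(|p|/W)$. Hence
\begin{equation}\label{easy}
|\Theta(e)|\lesssim\eta,\qquad|\Theta(S_{a})|=|\Theta(S_{a}-L_{Y_{a}}g)|\lesssim\eta,\qquad|\Theta(\varphi_{a}g)|\lesssim1.
\end{equation}
We claim that for each $a$ there is a number $c$ such that
\begin{equation}\label{mult}
|\Theta(\varphi S_{a})-c\,\Theta(\varphi g)|\lesssim\eta\qquad\text{both for }\varphi=1\text{ and for }\varphi=\varphi_{a}.
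\end{equation}
Granting this, the case $\varphi=1$ together with (\ref{three}) and (\ref{easy}) gives $|c|\lesssim\eta$. The case $\varphi=\varphi_{a}$ then gives $|\Theta(\varphi_{a}S_{a})|\lesssim\eta$. So $|\Theta(q)|\lesssim\eta$, as required.

\paragraph{Proof of (\ref{mult}):}
Let $S$ solve $\Box S=0$ with $S(0)=S_{a}$. Then
\[
\Box\nabla S=R\ast\nabla S,
\]
with no term $\nabla R\ast S$ (compare [10]). Indeed, on a vector field $Y$, each of the commutators $[\nabla_{s},\nabla_{i}]Y^{l}$ and $[\Delta,\nabla_{i}]Y^{l}$ equals $(\nabla_{l}Ric_{ij}-\nabla_{j}Ric_{il})Y^{j}+R\ast\nabla Y$, by the second Bianchi identity. The same cancellation occurs in each index of a tensor. Lemma \ref{heat} with $W=1$ and the Ricci identity now give
\begin{equation}\label{par}
|\nabla^{j+1}S|\lesssim\eta\,s^{-j/2},\qquad|\nabla^{j}[R,S]|\lesssim\eta\,s^{-(j+1)/2}.
\end{equation}
In particular, $|[R,S]|\lesssim\eta/\sigma$ at time $\sigma^{2}$. Lemma \ref{alg}(ii) provides $c$ such that $|Sv-cv|\lesssim\eta|v|$ on $\Pi$.

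Let $p=\varphi g$. In both cases $|\varphi|\leq W$, so $|\nabla^{j}p_{s}|\lesssim s^{-j/2}W$. Consider
\[
u=(\varphi S_{a})_{s}-\sym(Sp_{s}),
\]
where $Sp_{s}$ is the product of endomorphisms. It vanishes at $s=0$. By Lemma \ref{alg}(i),
\[
\Box u=2\mathring{R}u+\nabla S\ast\nabla p_{s}+[R,S]\ast p_{s}.
\]
By (\ref{par}) and Lemma \ref{heat}, $|\nabla^{j}u|\lesssim\eta\,\sigma^{1-j}$ at $(x_{o},\sigma^{2})$. Hence $|\vartheta(u)|\lesssim\eta$.

At $(x_{o},\sigma^{2})$ we have the sharper bounds
\[
|p_{s}|+|\nabla p_{s}|\lesssim1,\qquad|\nabla^{2}p_{s}|\lesssim1/\sigma.
\]
For $\varphi=\varphi_{a}$, they follow from Lemma \ref{heat} since $|\varphi|\leq\sigma W$. For $\varphi=1$, they follow from (\ref{shi}) since $p_{s}=g_{s}+2sRic$. Now expand $\vartheta(\sym((S-c)p_{s}))$ by the product rule. All indices in (\ref{theta}) refer to $\Pi$, so an undifferentiated factor $S-c$ acts only on vectors of $\Pi$. Therefore
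\[
|\vartheta(\sym((S-c)p_{s}))|\lesssim\sigma\left(\eta|\nabla^{2}p_{s}|+|\nabla S||\nabla p_{s}|+|\nabla^{2}S||p_{s}|\right)+\eta|p_{s}|\lesssim\eta.
\]
This proves (\ref{mult}). Q.E.D.

\medskip
\textbf{Proof of the theorem:}

Fix a smooth immersion $f_{o}$; every component of $Imm^{k}$ contains one. Choose $r_{o}\leq1$ so small that $r_{o}^{-2}f_{o}^{\ast}\bar{g}$ satisfies $\Phi<1$ and $\ell>\ell_{o}$. Let $c(t)$, $0\leq t\leq1$, be a smooth path from $f_{o}$ of length at most $L$. Put $g(t)=c(t)^{\ast}\bar{g}$ and
\[
r(t)=r_{o}\exp\Big(-A'\int_{0}^{t}(1+\|c_{t}\|_{G})\,dt\Big),\qquad\hat{g}(t)=r(t)^{-2}g(t).
\]
Suppose that $\hat{g}$ is regular on $[0,t]$. At time $t$,
\[
\hat{g}'=2A'(1+\|c_{t}\|_{G})\,\hat{g}+r^{-2}g'.
\]
By Lemmas \ref{sob} and \ref{dec}, the last term is $\eta$-admissible with
\[
\eta\lesssim r^{2-(m-1)/2}\|c_{t}\|_{G}\leq\|c_{t}\|_{G}.
\]
This is where we use $m\leq5$. If $A'$ is a large constant, Lemma \ref{key} shows that both inequalities defining regularity are strict at $t$, so they persist beyond $t$. Since regularity is a closed condition, $\hat{g}$ is regular on $[0,1]$.

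As $r\geq r_{o}e^{-A'(1+L)}$, Lemma \ref{sob} gives $\|h\|_{\infty}+\|\nabla h\|_{\infty}\leq C\|h\|_{G}$ for every vector field $h$ along $c(t)$. From here on, $C$ may depend on $f_{o}$ and $L$. Take $h=c_{t}$ and integrate. We find that points move a bounded distance in $N$ and that $g(t)$ is uniformly equivalent to $g(0)$. So the $1$-jets of $c(t)$ stay in a fixed compact set of injective jets, and (\ref{tame}) gives
\[
\|h\|_{H^{k}}\leq C(1+\|c(t)\|_{H^{k}})\|h\|_{G}.
\]
With $h=c_{t}$, Gronwall's inequality bounds $\|c(t)\|_{H^{k}}$. Any path in $Imm^{k}$ from $f_{o}$ can be approximated in $H^{1}([0,1],H^{k})$ by smooth paths from $f_{o}$, by mollifying and applying $\pi$. We conclude that on every metric ball of $Imm^{k}(M,N)$,
\begin{equation}\label{ball}
\|h\|_{H^{k}}\leq C\|h\|_{G},\quad\text{and the $1$-jets lie in a compact set of injective jets.}
\end{equation}
A Cauchy sequence for $G$ therefore converges in $H^{k}$, and its limit is an immersion into $N$. It also converges in the distance of $G$, because $G$ is continuous on $Imm^{k}$. The assertions about geodesics follow from the two facts at the end of \S2. Q.E.D.

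\section{Minimal Geodesics}

Let $I=[0,1]$, and let $E(c)=\int_{0}^{1}\|c_{t}\|_{G}^{2}dt$ be the energy of a path in $H^{1}(I,Imm^{k})$. Let $Diff^{k}$ be the group of $H^{k}$ diffeomorphisms of $M$. The following theorem holds for all $m\geq1$ and $k>m/2+1$.

\begin{theorem}\label{smooth}
Let $f_{o},f_{1}$ be smooth immersions. Let $c$ be a critical point of $E$, either among paths from $f_{o}$ to $f_{1}$, or among paths from $f_{o}$ to the orbit $f_{1}\circ Diff^{k}$. Then $c$ is smooth on $I\times M$.
\end{theorem}

\textbf{Proof: }As in [6], we obtain derivatives from invariance under reparametrization. The new point is to remove the degeneracy at conjugate points by a penalty of finite rank.

Since $dE(c)$ is invariant under $\iota$, it vanishes on variations normal to $N$. So we may work in $\tilde{N}$. We treat the orbit, and write $c(1)=f_{1}\circ\psi$. Choose smooth vector fields $X_{1},\dots,X_{l}$ spanning each tangent space of $M$. Let $\phi_{\tau}$ be the composition of their flows for the times $\tau_{1},\dots,\tau_{l}$. Parametrize the paths near $c$ which run from $f_{o}\circ\phi_{\tau}$ to the orbit by
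\[
c(\tau,p)=c+w+(1-t)(f_{o}\circ\phi_{\tau}-f_{o})+t(f_{1}\circ\exp_{\psi}\xi-f_{1}\circ\psi).
\]
Here $p=(w,\xi)$, $w\in H_{0}^{1}(I,H^{k})$, $\xi$ is an $H^{k}$ vector field along $\psi$, and $\exp$ belongs to a fixed smooth metric on $M$. (For a fixed end point, drop $\xi$ and let the last term be $t(f_{1}\circ\phi_{\tau}-f_{1})$.) This map is smooth because $f_{o}$ and $f_{1}$ are smooth. We have $c\circ\phi_{\tau}=c(\tau,p_{\tau})$, where $p_{\tau}$ is continuous in $\tau$ and $p_{0}=0$. By invariance, $p_{\tau}$ is a critical point of $E(c(\tau,\cdot))$.

Let $Q$ be the Hessian of $E(c(0,\cdot))$ at $0$. We claim that $\liminf Q(p_{j})>0$ for every sequence of unit vectors $p_{j}$ tending weakly to $0$. The corresponding variations $v_{j}=w_{j}+t\,df_{1}(\xi_{j})$ vanish at $t=0$, and their norms in $H^{1}(I,H^{k})$ are bounded above and below. By compactness, $v_{j}\rightarrow0$ in $C(I,H^{k'})$. The second derivative of the parametrization is pointwise quadratic in $\xi_{j}$. It tends weakly to $0$, and so contributes $o(1)$ to $Q(p_{j})$.

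By (\ref{BD}), $E=\int B_{c}(T,T)dt$ with $T=\mathcal{D}_{c}c_{t}$. The first two variations of $T$ are
\[
T_{j}'=\mathcal{D}_{c}\,\partial_{t}v_{j}+\mathcal{D}_{c}'(v_{j})c_{t},\qquad T_{j}''=2\mathcal{D}_{c}'(v_{j})\partial_{t}v_{j}+\mathcal{D}_{c}''(v_{j},v_{j})c_{t}.
\]
Both are bounded in $L^{2}(I,L^{2})$. Moreover $T_{j}''\rightarrow0$ in $L^{2}(I,H^{k'-k})$, and hence weakly in $L^{2}(I,L^{2})$. The variations of $B_{c}$ tend to $0$ uniformly. Therefore
\[
Q(p_{j})=2\int_{0}^{1}B_{c}(T_{j}',T_{j}')\,dt+o(1).
\]
Since $G$ is strong, $\|\partial_{t}v_{j}\|_{H^{k}}\leq C\|T_{j}'\|_{2}+C\|c_{t}\|_{H^{k}}\|v_{j}\|_{H^{k}}$. As $v_{j}(0)=0$, Gronwall's inequality gives $\|v_{j}\|_{H^{1}(I,H^{k})}\leq C\|T_{j}'\|_{L^{2}(I,L^{2})}$. The claim follows.

Let $P_{1},P_{2},\dots$ be the integrals over $I\times M$ against a sequence of smooth functions which is dense in $L^{2}$. For some $J$, the form $Q(p)+2J\sum_{i\leq J}P_{i}(v)^{2}$ is at least $\|p\|^{2}/J$, where $v$ is the variation belonging to $p$. Otherwise, unit vectors violating this for $J=1,2,\dots$ would tend weakly to $0$ and contradict the claim. Now $p_{\tau}$ is also a critical point of
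\[
p\longmapsto E(c(\tau,p))+J\sum_{i\leq J}\left[P_{i}(c(\tau,p))-P_{i}(c\circ\phi_{\tau})\right]^{2}.
\]
A change of variables shows that $P_{i}(c\circ\phi_{\tau})$ is smooth in $\tau$, so this functional is smooth in $(\tau,p)$. Its Hessian in $p$ at $(0,0)$ is invertible. By the implicit function theorem, $p_{\tau}$ is smooth near $\tau=0$. Hence so is $\tau\mapsto c\circ\phi_{\tau}\in H^{1}(I,H^{k})$.

Differentiating at $\tau=0$, we find that all derivatives of $c$ along $M$ lie in $H^{1}(I,H^{k})$. The geodesic $c$ thus has smooth position and velocity at some time, and it is smooth by \S2. Q.E.D.

\begin{corollary}
(Minimal geodesics between smooth shapes) Let $2\leq m\leq5$ and $k>m/2+3$. Any two points in the same component of $Imm(M,N)$ are joined by a smooth minimal geodesic. Any two points in the same component of $B_{i}(M,N)$ have smooth lifts which are joined by a smooth geodesic realizing their distance.
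\end{corollary}

\textbf{Proof: }We use the direct method, as in [3,5]. Let $c_{j}$ be a minimizing sequence for $E$ among paths from $f_{o}$ to $f_{1}\circ Diff^{k}$, with $c_{j}(1)=f_{1}\circ\psi_{j}$. By (\ref{ball}), a subsequence converges weakly in $H^{1}(I,H^{k})$, and strongly in $C(I,H^{k'})$, to a path $c$ of immersions. The sequence $\mathcal{D}_{c_{j}}\partial_{t}c_{j}$ is bounded in $L^{2}(I,L^{2})$. It converges weakly to $\mathcal{D}_{c}c_{t}$ in $L^{2}(I,H^{k'-k})$, and hence in $L^{2}(I,L^{2})$. Since $B_{c_{j}}\rightarrow B_{c}$ uniformly, $E(c)\leq\liminf E(c_{j})$.

The $\psi_{j}$ are uniformly bi-Lipschitz, so a subsequence converges to a homeomorphism $\psi$ with $c(1)=f_{1}\circ\psi$. As $f_{1}$ has smooth local left inverses, $\psi\in Diff^{k}$. Thus $c$ is a minimizer. By Theorem \ref{smooth}, $c$ is smooth, and therefore so is $\psi$. For $Imm(M,N)$, take $\psi_{j}=id$. Q.E.D.

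\medskip
For closed curves in Euclidean space and $k\geq2$, minimizers and optimal reparametrizations of class $H^{k}$ are constructed in [5]. Theorem \ref{smooth} shows that they are smooth whenever the two curves are.

\section{Incompleteness when $m\geq7$}

Let $T^{m}=(\R/2\pi\mathbb{Z})^{m}$.

\begin{theorem}
Let $m\geq7$. There is a smooth metric $\bar{g}$ on $N=\R^{8m}$, Euclidean outside a ball and arbitrarily close to the Euclidean metric in $C^{\infty}$, with the following property. For every metric (\ref{G}), of any order $k>m/2+1$, some smooth geodesic in $Imm(T^{m},N)$, defined on a bounded interval $[0,t_{\ast})$, has no limit among $C^{1}$ immersions as $t\rightarrow t_{\ast}$. In particular, $G$ is neither geodesically nor metrically complete.
\end{theorem}

A torus of size $\rho$ can be carried a unit distance by a nearly parallel vector field at a cost $O(\rho^{m/2})$, whatever the order of the metric. We arrange that carrying it around a suitable circuit reduces its size by a multiple of $\rho^{4}$.

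\medskip
\textbf{The Ambient Metric}

Let $N_{o}=\R^{3}\times\R\times\mathbb{C}^{2}$, with coordinates $x=(x_{0},x_{1},x_{2})$, $y$ and $z_{j}=u_{j}+iv_{j}$. Fix $\epsilon>0$ and give $N_{o}$ the metric
\[
|dx|^{2}+|dz|^{2}+(dy+\beta)^{2},\qquad\beta=\epsilon(x_{0}\beta_{0}+x_{1}\beta_{1}+x_{2}\beta_{2}),
\]
where
\[
\beta_{0}=\operatorname{Im}(\bar{z}_{1}dz_{1}),\quad\beta_{1}=\operatorname{Im}(2z_{1}\bar{z}_{2}\,dz_{1}+\bar{z}_{1}^{2}\,dz_{2}),\quad\beta_{2}=\operatorname{Im}(z_{1}\bar{z}_{2}\,dz_{1}).
\]
The circle acts isometrically by $(z_{1},z_{2})\mapsto(e^{i\theta}z_{1},e^{2i\theta}z_{2})$. Let $K$ be its Killing field. The reflection $(x,y,z)\mapsto(x,-y,\bar{z})$ is an isometry which reverses $K$. Its fixed set $\Sigma$ has Euclidean coordinates $(x,u)$. The skew endomorphism $A=\nabla K$ therefore interchanges the tangent and normal spaces of $\Sigma$.

On $N=N_{o}^{m}$, join the product metric to the Euclidean metric by a radial cut-off function which equals $1$ on a fixed ball containing everything below. The resulting metric $\bar{g}$ is invariant under $T^{m}$, and it tends to the Euclidean metric as $\epsilon\rightarrow0$.

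\medskip
\textbf{Nearly Parallel Directions}

Let $\rho=|u_{1}|+|u_{2}|$ be small and let $|x|\leq2$. Put $\Omega=diag(1,2)$. Along $\Sigma$, we have $K=\Omega u\cdot\partial_{v}$, $\beta_{i}=b^{i}\cdot dv$ and $\beta_{i}(K)=\varphi^{i}$, where
\begin{align*}
b^{0}&=(u_{1},0),&b^{1}&=(2u_{1}u_{2},u_{1}^{2}),&b^{2}&=(u_{1}u_{2},0),\\
\varphi^{0}&=u_{1}^{2},&\varphi^{1}&=4u_{1}^{2}u_{2},&\varphi^{2}&=u_{1}^{2}u_{2}.
\end{align*}

\begin{lemma}\label{slow}
Near $u=0$ there is a smooth distribution $\mathcal{H}\subset T\Sigma$ of rank three such that $|A^{j}X|\leq C_{j}\rho^{2j}|X|$ for all $X\in\mathcal{H}$ and all $j$. It is a graph over the $x$-directions: its vectors $X=\xi\cdot\partial_{x}+\zeta\cdot\partial_{u}$ satisfy
\[
\zeta=-\epsilon^{2}\sum_{i,j}x_{i}\xi_{j}V_{ij}(u)+O(\rho^{5}|\xi|),\qquad V_{ij}=\tfrac12\varphi^{i}\,\Omega^{-1}b^{j}+\tfrac14\varphi^{j}\,\Omega^{-2}\nabla_{u}\varphi^{i}.
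\]
\end{lemma}

\textbf{Proof: }Put $\varphi=\beta(K)$ and $b=\epsilon\sum x_{i}b^{i}$. The $1$-form dual to $K$ is
\[
K^{\flat}=\operatorname{Im}(\bar{z}_{1}dz_{1}+2\bar{z}_{2}dz_{2})+\varphi\,(dy+\beta),
\]
and $(AX)^{\flat}=\frac12dK^{\flat}(X,\cdot)$. For $X\in T\Sigma$, this gives
\[
(AX)^{\flat}=\left(\Omega\zeta+\tfrac12\varphi\,\partial_{\xi}b+O(\rho^{2})\zeta\right)\cdot dv+\tfrac12\left(\partial_{\xi}\varphi+\nabla_{u}\varphi\cdot\zeta\right)(dy+\beta),
\]
where $\partial_{\xi}=\xi\cdot\partial_{x}$. The forms $dv_{1},dv_{2},dy+\beta$ are orthonormal. Hence the symmetric operator $-A^{2}$ on $T\Sigma$ has the matrix
\[
\begin{pmatrix}O(\rho^{4})&F^{T}\\F&\Omega^{2}+O(\rho^{2})\end{pmatrix},\qquad F\xi=\tfrac12\varphi\,\Omega\,\partial_{\xi}b+\tfrac14(\partial_{\xi}\varphi)\nabla_{u}\varphi+O(\rho^{5})\xi,
\]
with $F=O(\rho^{3})$. Two eigenvalues are close to $1$ and $4$. By the min-max principle, the other three are $O(\rho^{4})$. Let $\mathcal{H}$ be the spectral subspace of these three. It is smooth because of the spectral gap, and $|A^{j}X|^{2}=\langle(-A^{2})^{j}X,X\rangle$ gives the first assertion. For an eigenvector in $\mathcal{H}$, the second row of the matrix gives $\zeta=-\Omega^{-2}F\xi+O(\rho^{5}|\xi|)$, which is the stated formula. Q.E.D.

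\medskip
\textbf{Proof of the theorem:}

For $j=1$ or $2$, let $x$ run around a unit square in the $(x_{0},x_{j})$-plane, starting at $0$ and oriented so that $\oint x_{j}dx_{0}=1$. Lift this circuit to a path in $\Sigma$ tangent to $\mathcal{H}$, and call the lift \emph{move $j$}. During the move, $u$ changes by $O(\rho^{3})$. Since $\nabla_{u}V_{ij}=O(\rho^{2})$, the net change is
\[
-\epsilon^{2}(V_{j0}-V_{0j})(u)+O(\rho^{5}).
\]
From the formulae above,
\begin{align*}
V_{10}&=(4u_{1}^{3}u_{2},\ u_{1}^{4}/4),&V_{01}&=(3u_{1}^{3}u_{2},\ u_{1}^{4}/4),\\
V_{20}&=(u_{1}^{3}u_{2},\ u_{1}^{4}/16),&V_{02}&=(u_{1}^{3}u_{2},\ 0).
\end{align*}
So up to $O(\rho^{5})$, move $1$ changes $u$ by $-\epsilon^{2}(u_{1}^{3}u_{2},0)$ and move $2$ changes it by $-\epsilon^{2}(0,u_{1}^{4}/16)$.

Start with $u_{1}=u_{2}>0$ small. Make move $1$ whenever $u_{1}\geq u_{2}$, and move $2$ otherwise. Each move shifts the ratio $u_{1}/u_{2}$ by $O(\rho^{3})$, downward in the first case and upward in the second, so the ratio stays in $[1/2,2]$. If $\rho_{\nu}$ is the value of $\rho$ after $\nu$ moves, then $\rho_{\nu+1}\leq\rho_{\nu}-\delta\rho_{\nu}^{4}$ for a fixed $\delta>0$. Therefore
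\[
\rho_{\nu}\leq(3\delta\nu)^{-1/3}.
\]

Let $p(t)$ be the resulting path in $\Sigma$ and let $X=p'(t)\in\mathcal{H}$. Define
\[
c(t,\theta)=(\theta_{1}\cdot p(t),\dots,\theta_{m}\cdot p(t)).
\]
The induced metric is the flat metric $|K|^{2}\sum d\theta_{i}^{2}$, and $|K|$ is comparable to $\rho$. If a vector $Y$ is extended along an orbit by the circle action, its covariant derivative in $\theta$ is the extension of $\nabla_{Y}K=AY$. By Lemma \ref{slow},
\[
|\nabla^{j}c_{t}|^{2}=m\,|K|^{-2j}|A^{j}X|^{2}\leq C\rho^{2j}|X|^{2}.
\]
The volume is $(2\pi|K|)^{m}$. Hence $\|c_{t}\|_{G}\leq C\rho^{m/2}|X|$, and the total length of $c$ is at most
\[
C\sum_{\nu\geq0}\rho_{\nu}^{m/2}\leq C+C\sum_{\nu\geq1}\nu^{-m/6}.
\]
This is finite because $m\geq7$.

It remains to produce a geodesic. The group $T^{m}$ acts on $Imm^{k}(T^{m},N)$ by $(\tau f)(\theta)=\tau\cdot f(\theta-\tau)$. The action is linear and preserves $G$. Its fixed points are the smooth maps $f_{P}(\theta)=\theta\cdot P$, where $P$ ranges over the open set $\mathcal{O}\subset N$ of points whose orbits have dimension $m$. Thus $G$ induces a smooth Riemannian metric on the finite dimensional manifold $\mathcal{O}$. The path $c$ lies in $\mathcal{O}$, has finite length and leaves every compact subset of $\mathcal{O}$. By the Hopf--Rinow theorem, $\mathcal{O}$ has a geodesic $P(t)$, $0\leq t<t_{\ast}<\infty$, with no limit in $\mathcal{O}$.

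The first variation of the energy at the path $f_{P(t)}$ is an invariant linear functional. Its value on any variation equals its value on the average of that variation over $T^{m}$, which is zero. (This is the principle of symmetric criticality [14].) So $f_{P(t)}$ is a geodesic of $G$. A limit among $C^{1}$ immersions as $t\rightarrow t_{\ast}$ would have the form $f_{P}$ with $P=\lim P(t)\in\mathcal{O}$, which is impossible. Q.E.D.

\medskip
When $m=6$, the series above diverges logarithmically, while the argument of \S3 falls short by a factor $r^{1/2}$. The first fact suggests the conjecture that Theorem \ref{main} holds for $m=6$ as well.

\section{References}

\begin{enumerate}
\item M. Bauer, P. Harms and P. Michor, ``Sobolev metrics on shape space of surfaces'', J. Geom. Mech., 3, 2011.

\item M. Bauer, C. Maor and P. Michor, ``Sobolev metrics on spaces of manifold valued curves'', Ann. Sc. Norm. Super. Pisa Cl. Sci., 24, 2023.

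\item M. Bauer, C. Maor and B. Wirth, ``Completeness of reparametrization-invariant Sobolev metrics on the space of surfaces'', arXiv:2512.01566, 2025.

\item J. Bemelmans, Min-Oo and E. Ruh, ``Smoothing Riemannian metrics'', Math. Z., 188, 1984.

\item M. Bruveris, ``Completeness properties of Sobolev metrics on the space of curves'', J. Geom. Mech., 7, 2015.

\item M. Bruveris, ``Regularity of maps between Sobolev spaces'', Ann. Global Anal. Geom., 52, 2017.

\item M. Bruveris, P. Michor and D. Mumford, ``Geodesic completeness for Sobolev metrics on the space of immersed plane curves'', Forum Math. Sigma, 2, 2014.

\item B. Chow, P. Lu and L. Ni, \emph{Hamilton's Ricci Flow}, Amer. Math. Soc., 2006.

\item R. Hamilton, \emph{Harmonic Maps of Manifolds with Boundary}, Lecture Notes in Math. 471, Springer, 1975.

\item B. Kotschwar, ``Ricci flow and the holonomy group'', J. Reine Angew. Math., 690, 2014.

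\item S. Lang, \emph{Fundamentals of Differential Geometry}, Springer, 1999.

\item P. Michor and D. Mumford, ``Riemannian geometries on spaces of plane curves'', J. Eur. Math. Soc., 8, 2006.

\item G. Nardi, G. Peyr\'e and F.-X. Vialard, ``Geodesics on shape spaces with bounded variation and Sobolev metrics'', SIAM J. Imaging Sci., 9, 2016.

\item R. Palais, ``The principle of symmetric criticality'', Comm. Math. Phys., 69, 1979.

\item T. Runst and W. Sickel, \emph{Sobolev Spaces of Fractional Order, Nemytskij Operators, and Nonlinear Partial Differential Equations}, de Gruyter, 1996.

\item J. Shah, ``$H^{o}$-type Riemannian metrics on the space of planar curves'', arXiv:math/0510192, 2005.
\end{enumerate}

\end{document}
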